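\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\spn}{span}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\tp}{^{\mathsf T}}
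\newcommand{\hw}{\widehat{\omega}}

\title{Hitting Sets of Size $m^{O(\log\log m)}$ for Read-Once Determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic construction of a hitting set of size
$m^{O(\log\log m)}$ for the polynomials
$\det(A_0+x_1A_1+\dots+x_mA_m)$ in which $A_1,\dots,A_m$ have rank at most one,
over any field of characteristic zero. The previous bound, $m^{O(\log m)}$,
comes from isolating weights for linear matroid intersection
(Gurjar and Thierauf, STOC 2017 and Computational Complexity 2020).

As an application, the blank entries of a rational matrix of size $N$ can be
filled in deterministic time $N^{O(\log\log N)}$ so that all submatrices have
maximum rank at once. This gives representations of transversal matroids and
gammoids, and maximally recoverable codes for every zero pattern of the
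parity-check matrix, within the same time.

The construction does not isolate a monomial. We show that a weighted order of
vanishing can always be lowered by a constant factor, either by an algebraic
shift of polylogarithmic degree or by one of polylogarithmically many changes
of the weights.
\end{abstract}
\newpage

\section{Introduction}

Many objects in coding theory and combinatorial optimization are obtained by
substituting generic values into a symbolic matrix. In the most common
situation each variable has a coefficient of rank one. A polynomial
\[
 f(x_1,\dots,x_m)=\det(A_0+x_1A_1+\dots+x_mA_m),
 \qquad \rk A_1,\dots,\rk A_m\le 1,
\]
is called a \emph{read-once determinant}. Examples are the Edmonds determinant of
a bipartite graph and the polynomial $\det(UXV\tp)$ with
$X=\diag(x_1,\dots,x_m)$, whose monomials are the common bases of two linear
matroids. A \emph{hitting set} for this class is a set of points on which no
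nonzero $m$-variate read-once determinant vanishes identically.

\paragraph*{Hitting sets and codes}
A code with generic behavior must make exponentially many determinants
nonzero simultaneously. An algorithm that tests one determinant is then of
little help, but a hitting set suffices. Chatterjee, Ghosh, Guo, Gurjar, Raj, and
Zhang~\cite{CGGGRZ26} followed this route to construct, in quasipolynomial
time, MDS$(3)$ Reed--Solomon codes and Reed--Solomon codes that are
list-decodable beyond the Johnson radius. Hitting sets for the same class are used
by Guo, Raj, Shangguan, and Zhang~\cite{GRSZ26} in their work on rank extractors and
subspace designs. The quasipolynomial running time in~\cite{CGGGRZ26} is inherited
from identity testing for read-once determinants, which is the problem we study.

\paragraph*{Isolation}
Fenner, Gurjar, and Thierauf~\cite{FGT16} derandomized the isolation
lemma~\cite{MVV87} for bipartite matching with quasipolynomial weights. Gurjar
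and Thierauf~\cite{GT20} extended this to linear matroid intersection and
obtained hitting sets of size $m^{O(\log m)}$ for read-once determinants. These
constructions have $\Theta(\log m)$ rounds, and each round costs a
factor $\poly(m)$.

\paragraph*{White-box algorithms and blow-ups}
Chatterjee, Ghosh, Gurjar, Raj, and Thierauf~\cite{CGGRT26} recently put
bipartite matching in NC by means of subspace designs; see also~\cite{KS26}. Their
criterion enlarges the matrix, so it does not produce scalar values for the
variables. The same distinction appears for transversal matroids and gammoids.
Koana and Kumabe~\cite{KK26} construct approximate representations by blocks of
columns in polynomial time, whereas deterministic constructions with
a single column per element take time $N^{O(\log N)}$~\cite{LMPSZ18,GT20}.

\subsection{Main Results}

We reduce the exponent from $\log m$ to $\log\log m$.

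\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $m$, runs in time
$m^{O(\log\log m)}$ and outputs a set $H\subseteq\Q^m$ with the following
property. For every field $K$ of characteristic zero and every nonzero read-once
determinant $f\in K[x_1,\dots,x_m]$, there is $h\in H$ with $f(h)\ne0$.
\end{theorem}

The set $H$ depends neither on the order of the matrices nor on their entries.
Our second result turns it into a single generic point.

\begin{theorem}\label{thm:completion}
Let a matrix over $\Q$ with $m$ blank entries be given, with total description
length $N$. In deterministic time $\poly(N)\cdot m^{O(\log\log m)}$ one can fill
the blanks with rational numbers so that every submatrix has the largest rank
that it has under any filling.
\end{theorem}

Put blanks at the edges of a bipartite graph and zeros elsewhere. The filled
matrix represents the transversal matroid of the graph. Every gammoid is a
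restriction of the dual of a transversal matroid that can be read off from its
digraph~\cite{IP73}. Hence both classes can be represented in time
$N^{O(\log\log N)}$. Read as a parity-check matrix, the filled matrix defines a
maximally recoverable code (cf.~\cite{GHJY14}): it corrects every erasure pattern
that some code with the same zero pattern corrects. These properties survive
reduction modulo any prime above a bound of the form $2^{N^{O(\log\log N)}}$.

\paragraph{Limitations.}
We do not reach polynomial size. The proof uses Hermitian inner products, so
unlike~\cite{GT20} it does not apply in small characteristic. Our points also lack the
Vandermonde form required in~\cite{CGGGRZ26}, and we claim no new Reed--Solomon
codes. Constants have not been optimized.

\subsection{Proof Idea}

For a nonzero multilinear polynomial $F$ and positive weights
$\omega\in\R^m$, let $\ord_\omega F$ and $\deg_\omega F$ be the least and the
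greatest weight of a monomial of $F$. We look for a point at which the order of
$f$ is zero. Two moves are available: shifting the variables, and multiplying
the weights by factors $1\pm\eta$. Both main results rest on the following
theorem, which says that one of these moves always makes progress.

Call a nonzero polynomial \emph{pure} if it is constant or has the form
$\det(UXV\tp)$. Call $\omega$ \emph{admissible} if its entries are odd positive
integers taking at most $\log^2m$ distinct values. We write $\circ$ for the
entrywise product.

\begin{theorem}\label{thm:step}
Let $\delta=2^{-19}$ and let $m$ be sufficiently large. One can construct in
polynomial time an integer $D=\poly(\log m)$, a multiset
$\cR\subseteq\{\pm1\}^m$ of size $\poly(\log m)$ with $\cR=-\cR$, and, for each
admissible $\omega$, a curve $g_\omega\in\Q[\xi]^m$ of degree less than $D$, such
that the following holds.

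Let $F$ be pure over a field $K\subseteq\C$, let $\deg_\omega F\le\mu$, and let
$\tau\in\C$ have degree $2D$ over $K$. Then at least one of these statements is true:
\begin{enumerate}
\item[(i)] $\ord_\omega F(x+g_\omega(\tau))\le(1-\delta)\mu$;
\item[(ii)] $\E_{r\in\cR}\,\ord_{\omega\circ(1+\eta r)}F\le(1-\delta\eta)\mu$
for every $\eta\in(0,1)$.
\end{enumerate}
\end{theorem}

The curve lies in a space $\cV$ of polylogarithmic dimension. By matroid
intersection duality, the gain from a shift is governed by the ranks of certain
linear matrices. We show that the single point $g_\omega(\tau)$ achieves a
constant fraction of the best gain in $\cV$. So if (i) fails, most of the degree of
$F$ is carried by a polynomial $G$ that is invariant under all translations in
$\cV$. Every nonzero derivative of such a $G$ has a point with tiny coordinates in its Newton
polytope. This yields a distribution on the monomials of $G$ whose
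elements are hard to predict from one another. We arrange the symmetric difference
of two independent samples into cycles, and use these cycles to show that almost
pairwise independent signs cannot be absorbed by dual potentials. That gives (ii).

Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:step} for $O(\log m)$
rounds, each of which costs only a factor $\poly(\log m)$.

Several ingredients come from earlier work. The potential
$\ord_\omega F\cdot\sum_e1/\omega_e$ is modeled on Clarkson's iterative
reweighting~\cite{Cla95}. Shifting to expose a small monomial is a standard
device in identity testing~\cite{ASS13}, and towers of field extensions are used for
codes in~\cite{ST23}. We use the normal forms of Gurvits~\cite{Gur04},
Barthe~\cite{Bar98}, and Forster~\cite{For02}; bounding a rank by moments after
scaling is as in~\cite{BDWY11}. The random-walk estimate in Lemma~\ref{lem:graph} is
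the entropy method of~\cite{BDKY15}. Lemma~\ref{lem:pure} refines the closure of
read-once determinants under limits~\cite{CGGR23}.

\section{Preliminaries and Notation}

We write $\log$ for $\log_2$. The number $m$ is sufficiently large, which can be
arranged by adding unused variables, and $o(\cdot)$ refers to $m\to\infty$. For
$p\in\R^m$ and $S\subseteq[m]$ put $p(S)=\sum_{e\in S}p_e$. The columns of matrices
$U,V$ are $u_e,v_e$, and $U_S$ is the submatrix of columns in $S$. A star
denotes the conjugate transpose, and $\|\cdot\|$ is the Euclidean or Frobenius norm.

We identify a multilinear monomial with its set of indices. The convex hull of
the indicator vectors of the monomials of $F$ is denoted by $P(F)$, and $\partial_S$ is
the derivative with respect to all variables in $S$.

\paragraph*{Polytopes}
We use two theorems of Edmonds; see~\cite{Sch03}. First, the intersection of the base
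polytopes of two matroids is the convex hull of their common bases. By the
Cauchy--Binet formula, for $F=\det(UXV\tp)\neq0$ with $U,V$ of size $n\times m$ this gives
\[
 P(F)=\{p\ge0:\ p([m])=n,\ \ p(S)\le\min(\rk U_S,\rk V_S)\text{ for all }S\}.
\]
Second, suppose that a nonnegative edge weighting of a graph has total weight $1$ at
each vertex and at least $1$ on the edges leaving each vertex set of odd size. Then
it is a convex combination of perfect matchings.

\paragraph*{Column form}
Let $\cD(K)$ be the set of nonzero polynomials
$\det(a_1+x_1b_1,\dots,a_m+x_mb_m)$ with $a_e,b_e\in K^m$. It is closed under
substitutions $x_e\mapsto\alpha_e+\beta_ex_e$ with $\beta_e\ne0$. If $K$ is
infinite, it contains every nonzero read-once determinant $f=\det(A_0+UXV\tp)$.
Indeed, choose $c$ such that $M=A_0+U\diag(c)V\tp$ is invertible. Then
$f=\det M\cdot\det\bigl(I_m+V\tp M^{-1}U\diag(x-c)\bigr)$.

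Let $U,V$ be of size $n\times m$, with $\rk V=n$, and let $A$ be an
$(m-n)\times m$ matrix whose kernel is the row space of $V$. Then
\begin{equation}\label{eq:stack}
 \det\begin{pmatrix}A\\UX\end{pmatrix}=c\cdot\det(UXV\tp)
 \qquad\text{for a constant }c\ne0.
\end{equation}
To see this, multiply on the right by the invertible matrix $(A^+\mid V\tp)$, where
$AA^+=I$. A nonzero derivative $\partial_e$ of a pure polynomial is again pure: pass
to the quotients by $u_e$ and $v_e$.

\paragraph*{Isotropic position}
Let $U$ be a complex matrix with $UU^*=I$, and put $p_e=\|u_e\|^2$. If
$\lambda_j\in[0,1]$ are the eigenvalues of $\sum_{e\in S}u_eu_e^*$, then
\begin{equation}\label{eq:cut}
 \rk U_S-p(S)\ \ge\ \sum_j\lambda_j(1-\lambda_j)
 \ =\sum_{e\in S,\ i\notin S}|u_e^*u_i|^2 .
\end{equation}

\subsection{Limits and Duality}

For a nonzero polynomial $f$ over $K(z)$, let $\low_z f$ be the first nonzero
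coefficient of its Laurent expansion in $z$. This is a polynomial over $K$. The
next lemma reduces the general case to the pure case.

\begin{lemma}\label{lem:pure}
Let $f\in\cD(K(z^2))$, let $w_1,\dots,w_m$ be odd integers, and let
$F=\low_z f(z^{w_1}x_1,\dots,z^{w_m}x_m)$. For all positive weights $\omega$
there is a set $S$ with $\omega(S)\le\frac12\deg_\omega F$ such that $\partial_SF$ is pure.
\end{lemma}

\begin{proof}
Let $v$ be the $z$-adic valuation. Fix a monomial $S_0$ of $F$, with indicator
vector $s$. From each pair $a_e,\,z^{w_e}b_e$ put the column used by $S_0$ into a
matrix $C$ and the other into $C'$. Let $R=C^{-1}C'$. The coefficient of the monomial
$S_0\triangle T$ is $\det C\cdot\det R[T,T]$. Hence all principal minors of $R$ have
nonnegative valuation. Since the $w_e$ are odd, each nonzero entry satisfies
$v(R_{ij})\equiv s_i+s_j+1\pmod 2$.

Give the arc $(i,j)$ length $v(R_{ij})$, allowing loops. Suppose that the least mean
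length $\gamma$ of a cycle is negative. After adding suitable real potentials,
all lengths are at least $\gamma$. A cycle with fewest arcs among the arcs of
length exactly $\gamma$ has no chord of that length. If $T$ is its vertex set, then
exactly one term of $\det R[T,T]$ has the least valuation $\gamma|T|<0$, a
contradiction. So there is no negative cycle, and there are integers $\pi_i$ such
that all $z^{\pi_i-\pi_j}R_{ij}$ are regular at $z=0$. Let $\bar R$ be the matrix of
their values there. If $\bar R_{ij}\ne0$, then $\pi_i+s_i$ and $\pi_j+s_j$ have
different parities.

Split $K^m=Z_0\oplus Z_1$ into coordinate subspaces according to this parity. Up
to a constant, $F=\det(\bar a_e+x_e\bar b_e)_e$, where $\bar a_e,\bar b_e$ are the
$e$th columns of $I$ and $\bar R$ in some order. Thus $[m]=E_0\sqcup E_1$, with
$\bar a_e\in Z_j$ and $\bar b_e\in Z_{1-j}$ for $e\in E_j$. Every monomial $B$ of $F$
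satisfies $|E_0\setminus B|+|E_1\cap B|=\dim Z_0$. A monomial $B$ of maximum
cardinality therefore maximizes both $|B\cap E_0|$ and $|B\cap E_1|$. By symmetry we may
assume that $S=B\cap E_1$ has $\omega(S)\le\frac12\deg_\omega F$.

By maximality, $\partial_SF$ contains no variable of $E_1$. It is thus a nonzero
determinant whose columns in $E_1$ are constant, each lying in $Z_0$ or $Z_1$. After
taking the quotient by these columns, it has the form~\eqref{eq:stack} in the
variables of $E_0$.
\end{proof}

Now let $F=\det(UXV\tp)\neq0$, with $U,V$ of size $n\times m$ over $K\subseteq\C$, and
let $\omega$ be positive. For $\pi\in\R^m$ and $t\in\R$ put
\[
 \Lo=\{e:\pi_e+\omega_e\le t\},\qquad \Hi=\{e:\pi_e>t\}.
\]
For $g\in\C^m$ define the linear map
\[
 M_{\pi,t}(g):\{y\in\text{row space of }V:\ y|_{\Hi}=0\}\to\C^n/\spn U_{\Lo},
 \qquad y\mapsto\sum_eg_ey_eu_e .
\]
In suitable bases its entries are linear forms in $g$ with coefficients in $K$.
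The following is weighted matroid intersection duality for the shifted polynomial.

\begin{lemma}\label{lem:dual}
For every $p\in P(F)$ and $g\in\C^m$,
\[
 \omega(p)-\ord_\omega F(x+g)=\min_\pi\int_{\R}
 \Bigl[\bigl(\rk U_{\Lo}-p(\Lo)\bigr)+\bigl(\rk V_{\Hi}-p(\Hi)\bigr)
 +\rk M_{\pi,t}(g)\Bigr]dt,
\]
where $\omega(p)=\sum_e\omega_ep_e$. The three terms of the integrand are nonnegative.
\end{lemma}

\begin{proof}
By~\eqref{eq:stack}, the monomials of $F(x+g)$ correspond to the bases that contain
one column from each pair $a_e=\binom{A_e}{g_eu_e}$, $b_e=\binom0{u_e}$. Give $a_e$ cost
$\pi_e$ and $b_e$ cost $\pi_e+\omega_e$, and let $c(\pi)$ be the least cost of an
arbitrary basis among these $2m$ columns. Edmonds' theorem and linear programming
duality give
\[
 \ord_\omega F(x+g)=\max_\pi\Bigl(c(\pi)-\sum_e\pi_e\Bigr).
\]
Put mass $1-p_e$ on $a_e$ and mass $p_e$ on $b_e$. This has total mass $m$ and cost
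$\sum_e\pi_e+\omega(p)$. By the greedy algorithm, this cost exceeds $c(\pi)$ by the
integral over $t$ of the rank minus the mass of the columns of cost at most $t$. These columns
are the $a_e$ with $e\notin\Hi$ and the $b_e$ with $e\in\Lo$. Their mass is
$m-|\Hi|-n+p(\Hi)+p(\Lo)$. Their rank is
$\rk U_{\Lo}+\rk A_{[m]\setminus\Hi}+\rk M_{\pi,t}(g)$, and
$\rk A_{[m]\setminus\Hi}=m-|\Hi|-n+\rk V_{\Hi}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:step}}

Throughout this section let
\[
 \theta=(\log m)^{-16}.
\]

\paragraph*{Colorings and signs}
Let $q$ be the least power of two with $q\ge(\log m)/\theta$. Read the binary digits of
$e\in[m]$ as the coefficients of a polynomial over $\mathbb F_2$, and let
$\chi_\beta(e)$ be its value at $\beta\in\mathbb F_q$. Two distinct indices receive the
same color $\chi_\beta$ for at most a $\theta$ fraction of the $\beta$. Let $\cR$ consist
of the vectors $r_e=(-1)^{\ell(\chi_\beta(e))}$, for all $\beta$ and all
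$\mathbb F_2$-affine maps $\ell:\mathbb F_q\to\mathbb F_2$. Then $\cR=-\cR$ and
\begin{equation}\label{eq:bias}
 |\E_{r\in\cR}\,r_er_i|\le\theta\qquad(e\ne i).
\end{equation}

\paragraph*{The curve}
Fix an admissible $\omega$. A \emph{weight class} is a level set of $\omega$. Let
$h_1,\dots,h_d$ be the indicator vectors of all intersections of a weight class with
a color class of some $\chi_\beta$. We add zero vectors so that
$d=q^2\lfloor\log^2m\rfloor$. Let $\cV$ be their span over $\C$. Let
$\sigma^{(1)},\dots,\sigma^{(D)}\in\{\pm1\}^d$ be a $4$-wise independent sample space of
uniform signs, with $D=\poly(d)$~\cite{ABI86}. Define $g_\omega$ by interpolation from
\[
 g_\omega(k)=\sum_j\sigma^{(k)}_jh_j\qquad(k=1,\dots,D).
\]

\begin{lemma}\label{lem:curve}
Let $M(g)$ be a matrix of linear forms over $K\subseteq\C$, and let $\tau$ have degree $2D$
over $K$. Then $\rk M(g_\omega(\tau))\ge\frac16\rk M(g)$ for every $g\in\cV$.
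\end{lemma}

\begin{proof}
Passing to a submatrix, assume that $M(g)$ is invertible of order $\rho\geq1$. Consider the
orbit of the tuple $(M(h_j))_j$ under left and right multiplication by
$\mathrm{SL}_\rho(\C)$. Let $(M_j)_j$ minimize $\sum_j\|M_j\|^2$ on the closure of this orbit.
The nonzero polynomial $\det\sum_jy_jM_j$ is the same throughout the closure, so the
minimizer is nonzero. Stationarity shows that $\sum_jM_jM_j^*$ and $\sum_jM_j^*M_j$ are scalar
matrices. After rescaling, both equal $I$.

Let $N=\sum_j\sigma_jM_j$ for a random sample point $\sigma$. Then $\E\tr NN^*=\rho$, and
\[
 \E\tr(NN^*)^2=\tr\Bigl(\sum_jM_jM_j^*\Bigr)^2
 +\sum_{j\ne k}\Bigl(\|M_jM_k^*\|^2+\tr(M_jM_k^*)^2\Bigr)\le3\rho,
\]
because $|\tr Y^2|\le\|Y\|^2$ and $\sum_{j,k}\|M_jM_k^*\|^2=\rho$. By Cauchy--Schwarz,
$\E\rk N\ge\rho/3$. Ranks do not increase in a limit, so some $M(g_\omega(k))$ has rank at
least $\rho/3$. Hence $M(g_\omega(\xi))$ has rank $\rho'\ge\rho/3$ over $K(\xi)$.

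A nonzero minor of order $\rho'$ lies in $K[\xi]$ and has degree at most $\rho'D$. It
vanishes to order at least $\rho'-\rk M(g_\omega(\tau))$ at $\tau$, and hence at all
$2D$ conjugates of $\tau$. Therefore $\rk M(g_\omega(\tau))\ge\rho'/2$.
\end{proof}

\paragraph*{Invariant polynomials}
Call a polynomial $G$ \emph{invariant} if its directional derivatives along
$h_1,\dots,h_d$ vanish. Equivalently, $G(x+h)=G(x)$ for all $h\in\cV$. Derivatives of an
invariant polynomial are invariant.

\begin{lemma}\label{lem:light}
If $G$ is pure and invariant over $\C$, then $P(G)$ contains a point whose
coordinates are all at most $\theta$.
\end{lemma}

\begin{proof}
We may assume that $G$ has degree $n\ge1$. Among the pairs with $G=\det(UXV\tp)$, choose
one that minimizes $\|U\|^2+\|V\|^2$. We may multiply $U$ or $V$ by a matrix of
determinant one, and we may replace $(u_e,v_e)$ by $(su_e,v_e/s)$. Minimality thus gives
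$\|u_e\|=\|v_e\|$ for all $e$ and shows that $UU^*$ and $VV^*$ are scalar. After multiplying $G$ by a
constant, $UU^*=VV^*=I$. By~\eqref{eq:cut}, the vector $p_e=\|u_e\|^2$ lies in $P(G)$.

Fix $e$ and $h\in\cV$. Apply Lemma~\ref{lem:dual} with all weights $1$ and $g=h$. The left
side is zero, so for some $\pi$ the three terms vanish for almost all $t$. Choose such
a $t$ in $(\pi_e,\pi_e+1)$. Then $e\notin\Lo\cup\Hi$, and~\eqref{eq:cut} shows that $u_e$ is
orthogonal to $U_{\Lo}$ and $v_e$ to $V_{\Hi}$. So $y=(v_e^*v_i)_i$ is in the domain of
$M_{\pi,t}(h)=0$. Pairing its image with $u_e$ gives
\[
 \sum_ih_i\,(v_e^*v_i)(u_e^*u_i)=0,
\]
where $h_i$ denotes the $i$th coordinate of $h$. Take for $h$ the indicator vector of the
color class of $e$ under $\chi_\beta$, and average over $\beta$. By Cauchy--Schwarz,
$p_e^2\le\theta\sum_i|v_e^*v_i|\,|u_e^*u_i|\le\theta p_e$.
\end{proof}

We need two more tools to show that reweighting lowers the order of an invariant
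polynomial. The first bounds the slack in the rank inequalities by a random matching.

\begin{lemma}\label{lem:matching}
Let $B,B'$ be column bases of a complex matrix $U$ of full row rank, and let
$p=\frac12(1_B+1_{B'})$. There is a random perfect matching $\cM$ of the set
$B\triangle B'$, with distribution depending only on $U$ and $p$, such that for all $S\subseteq[m]$
\[
 \rk U_S-p(S)\ge\tfrac14\,\E\,\#\{\text{edges of $\cM$ with exactly one end in }S\}.
\]
\end{lemma}

\begin{proof}
For $y\in\R^m$ let $\Sigma_y=\sum_e\exp(y_e)u_eu_e^*$. By Cauchy--Binet and the AM--GM
inequality, the smooth function $\ln\det\Sigma_y-\sum_ep_ey_e$ is bounded below. So its
gradient tends to zero along some sequence. The $e$th coordinate of the gradient is
$\|u_e^y\|^2-p_e$, where $u_e^y=\exp(y_e/2)\Sigma_y^{-1/2}u_e$. Passing to a convergent
subsequence, we obtain $\bar U$ with $\bar U\bar U^*=I$, $\|\bar u_e\|^2=p_e$, and
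$\rk\bar U_S\le\rk U_S$ for all $S$.

Give the pair $\{e,i\}$ weight $4|\bar u_e^*\bar u_i|^2$. The total weight at $e$ is
$4p_e(1-p_e)$, which is $1$ on $B\triangle B'$ and $0$ elsewhere. If $S\subseteq B\triangle B'$
has odd size, the eigenvalues in~\eqref{eq:cut} sum to $|S|/2$, so
$\sum_j\min(\lambda_j,1-\lambda_j)\ge\frac12$. The weight leaving $S$ is then
$4\sum_j\lambda_j(1-\lambda_j)\ge1$. By Edmonds' theorem, the weights are the edge
probabilities of a random perfect matching. Now apply~\eqref{eq:cut} to $\bar U$.
\end{proof}

The second tool says that the signs in $\cR$ are far from being differences of
potentials in any graph in which no label dominates a vertex.

\begin{lemma}\label{lem:graph}
Let $\Gamma$ be a loopless directed multigraph on at most $2m$ vertices. Each edge $a$ has
ends $a^+,a^-$, a label $e(a)\in[m]$, and a weight $w_a>0$. Let $W=\sum_aw_a$. Let $y_k\ge0$
be numbers with sum $Y$ such that, at every vertex $k$, the edges with any one label have total weight
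at most $\sqrt\theta\,y_k$. For a real function $\varphi$ on the vertices put
\[
 \cost_r(\varphi)=\sum_aw_a\dist\Bigl(r_{e(a)}\bigl(\varphi(a^+)-\varphi(a^-)\bigr),\,[\tfrac12,17]\Bigr).
\]
Then $\E_{r\in\cR}\min_\varphi\cost_r(\varphi)\ge W/8-O(\theta^{1/4}\log m)\,(W+Y)$.
\end{lemma}

\begin{proof}
Assume $W>0$ and discard isolated vertices. Let $d_k$ be the weighted degree of $k$.
Let $(X_t)$ be the stationary random walk on the undirected weighted graph that stays
put with probability $\frac12$, and let $Q^t_k$ be the law of $X_t$ given $X_0=k$. With
entropy in nats,
\[
 H(X_{t+1}\mid X_0)-H(X_t\mid X_0)=\E\,\mathrm{KL}\bigl(Q^t_{X_1}\,\|\,Q^{t+1}_{X_0}\bigr).
\]
All these entropies lie in $[0,\ln 2m]$. So the difference is at most $\frac18$ for some
$t<t_0:=\lceil8\ln2m\rceil$. By Pinsker's inequality, the expected total variation
distance between $Q^t_{X_1}$ and $Q^{t+1}_{X_0}$ is at most $\frac14$. Separate the cases
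in which the first step stays or moves, and use the triangle inequality. This shows that the
$w$-average distance between $Q^t_{a^+}$ and $Q^t_{a^-}$ is at most $\frac12$. Thus
\[
 \nu_c(a):=\min\bigl(Q^t_{a^+}(c),Q^t_{a^-}(c)\bigr)\quad\text{satisfies}\quad
 \sum_{a,c}w_a\nu_c(a)\ge W/2,\qquad\sum_c\nu_c(a)\le1,
\]
where $c$ ranges over the vertices. These numbers do not depend on $r$.

For each $r$ take a minimizer $\varphi$. Let $\varphi_c$ be the function $\varphi-\varphi(c)$ clipped
to the interval $[-\rho,\rho]$, where $\rho=72t_0$. We estimate in two ways the sum
\[
 \Phi=\sum_{a,c}w_a\nu_c(a)\,r_{e(a)}\bigl(\varphi_c(a^+)-\varphi_c(a^-)\bigr).
\]
Since $\cost_r(\varphi)\le\cost_r(0)=W/2$, one step of the walk changes $\varphi$ by at most
$9$ in expected absolute value. By Markov's inequality, the pairs $(a,c)$ for which an end of $a$ is
clipped contribute at most $2W\cdot9t/\rho\le W/4$ to $\sum w_a\nu_c(a)$. Clipping
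multiplies a difference by a factor in $[0,1]$. Hence
\[
 \Phi\ge\tfrac12\cdot\tfrac W4-\cost_r(\varphi).
\]
On the other hand, $\Phi=\sum_{k,c}\varphi_c(k)\sum_e\gamma_{k,c,e}\,r_e$, with coefficients that do not
depend on $r$ and satisfy $|\gamma_{k,c,e}|\le Q^t_k(c)\sqrt\theta\,y_k$ and
$\sum_e|\gamma_{k,c,e}|\le Q^t_k(c)\,d_k$. By~\eqref{eq:bias},
\[
 \E_r\Bigl|\sum_e\gamma_{k,c,e}\,r_e\Bigr|
 \le Q^t_k(c)\bigl(\sqrt\theta\,y_kd_k+\theta d_k^2\bigr)^{1/2}
 \le Q^t_k(c)\,\theta^{1/4}(y_k+d_k).
\]
Therefore $\E_r\Phi\le\rho\,\theta^{1/4}(Y+2W)$.
\end{proof}

\begin{lemma}\label{lem:reweight}
Let $G$ be pure and invariant over $\C$, and homogeneous in the variables of each weight
class. Then for $\eta\in(0,1)$,
\[
 \E_{r\in\cR}\,\ord_{\omega\circ(1+\eta r)}G\le(1-2^{-14}\eta)\deg_\omega G.
\]
\end{lemma}

\begin{proof}
We may assume that $G=\det(UXV\tp)$ is not constant. Let $\hw_e$ be the largest power of
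$16$ not exceeding $\omega_e$, and call $E_s=\{e:\hw_e=16^s\}$ a \emph{band}. At most
$\log^2m$ bands are nonempty. All monomials of $G$ have the same number $n_s$ of elements in
$E_s$. Put $\Omega=\sum_s16^sn_s\ge\frac1{16}\deg_\omega G$.

\smallskip\noindent\emph{Step 1: a random monomial.}
Choose a monomial $B=\bigcup_sB_s$, with $B_s\subseteq E_s$, in increasing order of $s$. Given
$B_{<s}$, the set $B_s$ is uniform among the $n_s$-subsets of $E_s$ for which $B_{<s}\cup B_s$ is
contained in a monomial. Toss a fair coin for each index, and let $A_s$ be the set of
elements of $B_s$ whose coin shows heads. Call $e\in E_s$ \emph{predictable} if
\[
 \Pr[\,e\in B_s\setminus A_s\mid B_{<s},A_s\,]>\sqrt\theta .
\]
The set of predictable elements of $E_s$ is determined by $(B_{<s},A_s)$ and has size at most
$n_s/\sqrt\theta$.

\begin{claim}\label{cl:predict}
The expected number of predictable elements of $B_s\setminus A_s$ is at most
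$8n_s/\log(1/\theta)$.
\end{claim}

\begin{proof}
Condition on $B_{<s}$, and let $\cH$ be the family from which $B_s$ is drawn. Suppose that $C$
is contained in a member of $\cH$ and $|C|=n_s-k$. The derivative $\partial_{B_{<s}\cup C}G$ is
pure and invariant, and each of its monomials has $k$ elements in $E_s$. By
Lemma~\ref{lem:light}, at least $k/\theta$ elements of $E_s$ occur in it. By induction on $k$,
there are at least $k!\,\theta^{-k}$ ordered ways to complete $C$ to a member of $\cH$. So $C$ lies
in at least $\theta^{-k}$ members.

Let $Z$ be the set of predictable elements of $B_s\setminus A_s$. Put $k=|Z|$ and
$C=B_s\setminus Z$. Let $C'$ be a uniform member of $\cH$ containing $C$. With entropy in bits,
\[
 H(C)+\E k\cdot\log(1/\theta)\le H(C,C')\le\log|\cH|+n_s .
\]
Given $C$, there are at most $2^{n_s}$ choices for $A_s\subseteq C$. Given both, there are at most
$(n_s/\sqrt\theta)^k/k!\le4^{n_s}\theta^{-k/2}$ choices for $Z$. Hence
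\[
 \log|\cH|=H(B_s)\le H(C)+3n_s+\tfrac12\,\E k\cdot\log(1/\theta).
\]
Adding the two inequalities proves the claim.
\end{proof}

Let $B'$ be an independent copy of $B$, and let $\Delta=B\triangle B'$. By
Claim~\ref{cl:predict} and independence,
$\E|B_s\cap B'|=2\,\E|(B_s\setminus A_s)\cap B'|\le 16n_s/\log(1/\theta)+2\sqrt\theta\,n_s$. Hence
\begin{equation}\label{eq:delta}
 \E\,\hw(\Delta)=(2-o(1))\,\Omega .
\end{equation}

\smallskip\noindent\emph{Step 2: potentials.}
Given $B,B'$, draw matchings $\cM_U$ and $\cM_V$ of $\Delta$ independently from
Lemma~\ref{lem:matching}, applied to $U$ and to $V$. Introduce two \emph{nodes} $e^U,e^V$ for each
$e\in[m]$. Regard $\cM_U$ as a matching on the nodes $e^U$ and $\cM_V$ as one on the nodes
$e^V$. For a fixed real function $\varphi$ on the $2m$ nodes, and for $b\in\R^m$, put
\begin{align*}
 J(\varphi)&=\E\sum_{\{k,k'\}\in\cM_U\cup\cM_V}|\varphi(k)-\varphi(k')|,\\
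 J^*(b)&=\min\{J(\varphi):\varphi(e^U)-\varphi(e^V)=b_e\text{ for all }e\}.
\end{align*}
Apply Lemma~\ref{lem:dual} with positive weights $\omega'$, with $g=0$, and with $p=\E\,1_B$.
Bound the integrand by Lemma~\ref{lem:matching}, and set $\varphi(e^U)=\pi_e+\omega'_e$ and
$\varphi(e^V)=\pi_e$. Integrating over $t$ gives
\[
 \omega'(p)-\ord_{\omega'}G\ge\tfrac14J^*(\omega').
\]
Since $J^*$ is a seminorm,
$J^*(\omega+\eta r\circ\omega)+J^*(\omega-\eta r\circ\omega)\ge2\eta J^*(r\circ\omega)$. As $\cR=-\cR$, we get
\[
 \E_r\ord_{\omega\circ(1+\eta r)}G\le\deg_\omega G-\tfrac\eta4\,\E_rJ^*(r\circ\omega).
\]
It remains to prove that $\E_rJ^*(r\circ\omega)\ge\Omega/256$.

\smallskip\noindent\emph{Step 3: walks on cycles.}
Join $e^U$ to $e^V$ for each $e\in\Delta$. Together with the two matchings, these edges form
disjoint cycles. To \emph{cross} an index $i$ means to traverse the edge $i^Ui^V$. For each $e$, draw an
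independent budget $\ell_e$ uniformly from $(0,\hw_e/64)$. Each $e\in\Delta$ has two walks along its
cycle. They start at $e^U$ and at $e^V$, in each case with a matching edge. Each walk
\emph{stops} on arriving at an index whose crossing would raise the total $\hw$-weight crossed
by that walk above $\ell_e$. Let $k_e^+$ and $k_e^-$ be the nodes at which the walks from $e^U$ and $e^V$ stop.
A walk of $e$ cannot cross $e$. Either both walks go round the whole cycle and stop at $e$, in which
case we say that $e$ \emph{returns}, or both stop at indices other than $e$.

Call $e\in\Delta$ \emph{free} if no walk crosses it and both of its walks stop at indices
$i$ with $\hw_i\le\hw_e$. The crossed indices have total weight at most $\hw(\Delta)/32$. If two
walks with the same orientation share a matching edge, then one of them crosses the
starting index of the other. So, among the walks of uncrossed indices, at most two use any
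matching edge and at most two stop at any index. The uncrossed indices that are not free
therefore have weight at most $\frac2{16}\hw(\Delta)$. Thus the free indices have weight at least
$\frac34\hw(\Delta)$. By symmetry, half of their expected weight lies in $B\setminus B'$.

Call $e\in E_s$ \emph{usable} if all of the following hold:
\begin{itemize}
\item $e$ is free, lies in $B_s\setminus A_s$, and is not predictable;
\item each index $i\neq e$ at which a walk of $e$ stops lies in $B'\cup B_{<s}\cup A_s$.
\end{itemize}
The coins are independent of the monomials, matchings, and budgets. For a free $e\in B$, all
conditions except unpredictability are ensured by the outcomes of at most three coins. By~\eqref{eq:delta}
and Claim~\ref{cl:predict},
\begin{equation}\label{eq:usable}
 \E\,\hw(\{e:e\text{ is usable}\})\ge\tfrac18\cdot\tfrac12\cdot\tfrac34\cdot2\Omega-o(\Omega)\ge\Omega/12 .
\end{equation}

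\smallskip\noindent\emph{Step 4: one graph for each band.}
Define a graph $\Gamma_s$ on the $2m$ nodes. For $e\in E_s$ and nodes $k^+,k^-$, it has an edge
with label $e$, ends $k^+,k^-$, and weight
\[
 \hw_e\cdot\Pr[\,e\text{ is usable and does not return},\ k_e^+=k^+,\ k_e^-=k^-\,],
\]
if this number is positive. There are no loops, since walks of opposite orientations arrive
at an index through different nodes. The graph does not depend on $r$. Let $W_s$ be its total weight.

Let $k$ be a node of an index $i\ne e$. Given everything but the budgets, only one walk of $e$
can stop at $k$, and it does so only if $\ell_e$ lies in a certain interval of length $\hw_i$. This has
probability at most $64\hw_i/\hw_e$. Moreover,
\[
 \Pr[\,e\in B_s\setminus A_s,\ e\text{ is not predictable},\ i\in B'\cup B_{<s}\cup A_s\,]
 \le\sqrt\theta\,\Pr[\,i\in B\cup B'\,],
\]
as one sees by conditioning on $(B',B_{<s},A_s)$. So the edges with label $e$ at $k$ have weight
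at most $\sqrt\theta\,y_k$, where $y_k=64\hw_i\Pr[i\in B\cup B']$. Lemma~\ref{lem:graph} therefore
applies to $\Gamma_s$ with $Y\le256\,\Omega$.

Now fix $r$, and let $\varphi$ satisfy $\varphi(e^U)-\varphi(e^V)=r_e\omega_e$ for all $e$. Let $J_e$ be
the sum of $|\varphi(k)-\varphi(k')|$ over the matching edges of the first walk of $e$, plus the
same sum for the second walk. By Step~3, $\E\sum_{e\text{ usable}}J_e\le2J(\varphi)$. The
crossings made by one walk change $\varphi$ by at most $16\ell_e\le\hw_e/4$ in total. Hence
\[
 |\varphi(k_e^+)-\varphi(k_e^-)-r_e\omega_e|\le J_e+\hw_e/2 .
\]
If $e$ returns, the left side is $2\omega_e$, so $J_e\ge\hw_e$. In any case $1\le\omega_e/\hw_e<16$ gives
\[
 J_e\ge\hw_e\dist\Bigl(r_e\bigl(\varphi(k_e^+)-\varphi(k_e^-)\bigr)/\hw_e,\,[\tfrac12,17]\Bigr).
\]
Let $W'$ be the expected weight of the usable indices that return. We have shown that
$2J(\varphi)$ is at least $W'$ plus the sum over $s$ of $\cost_r(16^{-s}\varphi)$ in $\Gamma_s$.
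By Lemma~\ref{lem:graph} and~\eqref{eq:usable},
\[
 2\,\E_rJ^*(r\circ\omega)\ge\tfrac18\Bigl(W'+\sum_sW_s\Bigr)-O(\theta^{1/4}\log^3m)\,\Omega
 \ge\Omega/96-o(\Omega)\ge\Omega/128. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Suppose that (i) fails; in particular $F$ is not constant. Choose $g^*\in\cV$ to minimize
$\nu=\ord_\omega F(x+g^*)$. Apply Lemma~\ref{lem:dual} with any $p\in P(F)$, and use for
$g^*$ the vector $\pi$ that is optimal for $g_\omega(\tau)$. Since $\omega(p)\le\mu$,
Lemma~\ref{lem:curve} gives
\[
 \mu-\nu\le6\bigl(\mu-\ord_\omega F(x+g_\omega(\tau))\bigr)\le6\delta\mu .
\]

Let $G_1$ be the part of $F(x+g^*)$ of weight $\nu$. We claim that $G_1$ is invariant. Suppose
that the generator $h_j$ is supported on the class of weight $w$, and let $\omega(S)=\nu-w$. By the minimality
of $\nu$, the polynomial $\partial_SF$ vanishes on $\cV$. So its derivative along $h_j$ vanishes at
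$g^*$. That value is the coefficient of $S$ in the derivative of $G_1$ along $h_j$, which proves the claim.

Number the weight classes $0,\dots,L-1$, and let $j(e)$ be the number of the class of $e$. Choose an odd
$N>m$ and put $w_e=2N^L\omega_e+N^{j(e)}$. The part $G_2$ of $F(x+g^*)$ of least $w$-weight is a
component of $G_1$ that is homogeneous in each weight class. It is invariant, because each $h_j$ is
supported on a single class. Apply Lemma~\ref{lem:pure} to $F(x+g^*)\in\cD(\C)$ and $w$. We obtain a set
$S$ with $\omega(S)\le\nu/2$ such that $G=\partial_SG_2$ is pure. Lemma~\ref{lem:reweight} applies to $G$, and
$\deg_\omega G=\nu-\omega(S)\ge\nu/2\ge\mu/4$.

If $B$ is a monomial of $G$, then $B\cup S$ is a monomial of $F(x+g^*)$. So it is contained in a
monomial of $F$, whose other elements have total weight at most $\mu-\nu$. Therefore
\begin{align*}
 \E_r\ord_{\omega\circ(1+\eta r)}F
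 &\le(1-2^{-14}\eta)\deg_\omega G+\omega(S)+(1+\eta)(\mu-\nu)\\
 &\le\mu-2^{-16}\eta\mu+6\delta\eta\mu\le(1-\delta\eta)\mu. \qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $\eta=\delta/8=2^{-22}$ and $T=\lceil3\eta^{-2}\ln m\rceil$. Let $u,z$ be indeterminates, and put
\[
 \tau_j=u^{(2D)^{T-j}},\qquad z_j=z^{2^{T-j}}\qquad(0\le j\le T).
\]

\paragraph*{The generator}
Start with $\omega^{0}=(1,\dots,1)$. In round $j=1,\dots,T$ make one of the following $1+|\cR|$ moves.
\begin{itemize}
\item \emph{Shift:} put $g^j=g_{\omega^{j-1}}(\tau_j)$ and $\omega^j=\omega^{j-1}$.
\item \emph{Reweight by $r\in\cR$:} put $g^j=0$ and $\omega^j=\omega^{j-1}\circ(\eta^{-1}+r)$.
\end{itemize}
The entries of $\omega^j$ are odd and take at most $T+1\le\log^2m$ values, so $\omega^j$ is admissible.
A sequence of moves defines a map $\alpha\in\Q[u,z]^m$ by
\[
 \alpha_e=\sum_{j=1}^Tg^j_e\prod_{i=1}^jz_i^{\,\omega^{i-1}_e}.
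\]

\begin{lemma}\label{lem:generator}
For every nonzero read-once determinant $f$ in characteristic zero, some sequence of moves gives
$f(\alpha(u,z))\ne0$.
\end{lemma}

\begin{proof}
We may assume that $f\in\cD(K)$ with $K$ finitely generated over $\Q$, and we embed $K(u)$ in $\C$.
Let $K_j=K(\tau_j)$. Then $\tau_j$ has degree $2D$ over $K_{j-1}$. Put $f_0=f$ and
\[
 f_j(x)=f_{j-1}\bigl(z_j^{\,\omega^{j-1}}\circ(x+g^j)\bigr)\in\cD(K_j(z_j)),
\]
where $z_j^{\,\omega}$ has entries $z_j^{\,\omega_e}$. Then $f_T(0)=f(\alpha)$. Define
\[
 \mu_j=\ord_{\omega^j}\bigl(\low_{z_j}f_j\bigr),\qquad
 \Theta_j=\mu_j\sum_e1/\omega^j_e .
\]
We show that the move in round $j$ can be chosen so that $\Theta_j\le(1-\eta^2)\Theta_{j-1}$.

Write $\omega=\omega^{j-1}$ and $\mu=\mu_{j-1}$, and let
$F=\low_{z_j}f_{j-1}(z_j^{\,\omega}\circ x)$. Then $\low_{z_j}f_j=F(x+g^j)$. Some monomial of weight
$\mu$ has a coefficient of least valuation in $f_{j-1}$. The substitution adds the weight of each
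monomial to the valuation of its coefficient. Hence $\deg_\omega F\le\mu$. If $\mu=0$, then $F$ is
constant and any move will do, so assume $\mu>0$.

Since $z_{j-1}=z_j^2$, Lemma~\ref{lem:pure} gives a set $S$ with $\omega(S)\le\mu/2$ such that
$\partial_SF$ is pure over $K_{j-1}$. Apply Theorem~\ref{thm:step} to $\partial_SF$, with $\tau=\tau_j$ and the
degree bound $\mu-\omega(S)\ge\mu/2$. Note that
$\ord_{\omega'}F(x+g)\le\omega'(S)+\ord_{\omega'}(\partial_SF)(x+g)$ for all $\omega'$ and $g$.

In case (i), the shift gives $\mu_j\le(1-\delta/2)\mu$, which suffices. In case (ii), put
$\omega'=\omega\circ(1+\eta r)$. Then
\[
 \E_r\left[\frac{\ord_{\omega'}F}{\mu}+\frac{\sum_e1/\omega'_e}{\sum_e1/\omega_e}\right]
 \le1-\frac{\delta\eta}2+\frac1{1-\eta^2}\le2-2\eta^2 .
\]
By the AM--GM inequality, the product of the two ratios is at most $1-\eta^2$ for some $r$. Scaling all
weights by $\eta^{-1}$ does not change this product, so reweighting by this $r$ suffices.

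Finally, $\Theta_0\le m^2$ gives $\Theta_T<1$. A positive order is at least the smallest weight, and
would force $\Theta_T\ge1$. Hence $\mu_T=0$, and so $f_T(0)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $(1+|\cR|)^T=m^{O(\log\log m)}$ sequences of moves. Each $\alpha_e$ has degree at most
$(2D)^T=m^{O(\log\log m)}$ in $u$, and at most $T2^T(\eta^{-1}+1)^T=\poly(m)$ in $z$. Let $N$ exceed
$m$ times both of these bounds. Since $f$ is multilinear, $f(\alpha)$ has degree less than $N$ in each of
$u$ and $z$. Let $H$ consist of the values of all the maps $\alpha$ on the grid $[N]^2$. By
Lemma~\ref{lem:generator}, $H$ is a hitting set. Its size, the bit lengths of its points, and the time
needed to list them are all $m^{O(\log\log m)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:completion}}

\begin{proof}
Put distinct variables in the blanks. Every minor is then a read-once determinant. It suffices to find
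one point at which all the nonzero minors remain nonzero.

Let $H$ be the set from Theorem~\ref{thm:main}. By interpolation, compute a curve $c\in\Q[\xi]^m$ that
passes through the points of $H$ at $\xi=1,\dots,|H|$. Substitute $c$ into the blanks. Every nonzero minor
becomes a nonzero polynomial in $\xi$. After multiplying the matrix by a common denominator, its entries
lie in $\mathbb Z[\xi]$. Let $\Lambda\ge1$ be an integer bounding the sum of the absolute values of the
coefficients of each entry. We can compute such a $\Lambda$ with
$\log\Lambda\le\poly(N)\cdot m^{O(\log\log m)}$.

Every coefficient of a minor has absolute value at most $(N\Lambda)^N$. A nonzero integer root of a nonzero
integer polynomial divides its lowest nonzero coefficient. So no nonzero minor vanishes at
$\xi_0=(N\Lambda)^N+1$, and $c(\xi_0)$ is the required filling.
\end{proof}

\paragraph*{AI Disclosure:}
The results, proofs, and text of this paper were produced by an AI system. They have not been refereed.

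\end{document}
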